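# Hyperbolic groups whose boundary is a tree of manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the boundary of a torsion-free hyperbolic group is a tree of $n$-manifolds, $n\ge3$, which are not all simply connected. We show that the group is, in a canonical way, the quotient of a relatively hyperbolic group by a free product of manifold groups. For $n=3$ this relatively hyperbolic group has boundary $S^3$. For aspherical manifolds it is a Poincaré duality pair. If moreover $n\ge4$ and the manifolds satisfy the Farrell–Jones conjecture, the original group is the fundamental group of a compact aspherical manifold with its boundary coned off. As an application, we prove quasi-isometric rigidity of the groups of Mosher and Sageev.

## Introduction

Only for a few spaces is it known what the topology of the Gromov boundary says about a hyperbolic group. The Cantor set characterizes virtually free groups, and the circle virtually Fuchsian ones. The case of $S^2$ is Cannon's conjecture, a proof of which has been announced in [O]. A torsion-free group with boundary $S^n$, $n\ge5$, is the fundamental group of a closed aspherical manifold, by Bartels, Lück and Weinberger [BLW]. Lafont and Tshishiku [LT] proved the analogue for high-dimensional Sierpiński compacta. In this paper we treat the trees of manifolds $\mathcal X(\mathcal M)$ of Jakobsche [J], where $\mathcal M$ is a finite family of closed connected $n$-manifolds.

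Świątkowski [Sw1] showed that these spaces occur as Gromov boundaries in every dimension. His groups come from pseudomanifolds with isolated singular points, whose links belong to $\mathcal M$. Deleting the singular points gives a larger group, which maps onto the original one. Our first result says that such a larger group always exists, and can be read off from the boundary.

**Theorem 1.** *Let $G$ be a torsion-free hyperbolic group with $\partial G\cong\mathcal X(\mathcal M)$, where $n\ge3$ and some member of $\mathcal M$ is not simply connected. Then there is a canonical extension*
$$1\to K\to\Gamma\to G\to1$$
*with the following properties.*

1. *$K$ is the free product of countably many copies of each group $\pi_1M$, $M\in\mathcal M$.*
2. *$\Gamma$ is finitely generated and relatively hyperbolic. Its maximal parabolic subgroups are the maximal one-ended finitely generated subgroups of $K$.*
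3. *If $n=3$, or if each $M\in\mathcal M$ is covered by $\mathbb R^n$, $S^n$ or $S^{n-1}\times\mathbb R$, then the Bowditch boundary of $\Gamma$ is $S^n$.*

For aspherical manifolds this gives a converse to the main theorem of [Sw1], and a counterpart of [BLW].

**Theorem 2.** *In the setting of Theorem 1, let all members of $\mathcal M$ be aspherical.*

1. *$\Gamma$ with its peripheral subgroups is a Poincaré duality pair of dimension $n+1$, and $G$ is obtained from $\Gamma$ by killing these subgroups.*
2. *Suppose that $n\ge4$ and that the groups $\pi_1M$ satisfy the full Farrell–Jones conjecture, as hyperbolic, $CAT(0)$ and solvable groups do. Then $\Gamma=\pi_1W$ for a compact aspherical $(n+1)$-manifold $W$ whose boundary components are $\pi_1$-injective and homeomorphic to members of $\mathcal M$. Collapsing each of them to a point gives an aspherical space with fundamental group $G$.*

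Let $M$ be a non-compact finite volume hyperbolic $(n+1)$-manifold. Assume that its cusps have disjoint horoball neighbourhoods, bounded by tori on which all closed geodesics are longer than $2\pi$. Mosher and Sageev [MS] showed that killing the cusp subgroups produces a hyperbolic group $G(M)$; see also [FM]. By [Sw1], all these groups have the same boundary $\mathcal X(T^n)$. We classify them up to quasi-isometry.

**Theorem 3.** *Let $M,M'$ be as above, of dimension at least 4.*

1. *If $G(M)$ and $G(M')$ are isomorphic, then $M$ and $M'$ are isometric.*
2. *If $G(M)$ and $G(M')$ are quasi-isometric, then they are commensurable.*
3. *$G(M)$ has finite index in its quasi-isometry group.*

The closest earlier work concerns Dehn filling. Groves, Manning and Sisto [GMS] approximate the boundary of a deep filling of a given relatively hyperbolic group. Dahmani and Guirardel [DG] recognize such a group from many of its fillings. In [GHM] a filling is undone, by drilling cyclic subgroups out of hyperbolic groups with boundary $S^2$. Here only one quotient is given, and no depth or separation hypothesis is made.

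The proofs rest on two new ingredients. The Čech fundamental group of a tree of manifolds is an inverse limit of free products [FG]. We show that homeomorphisms preserve its subgroup of finite words, up to conjugacy. It follows that they lift to a compact "universal cover" $\hat Z$, and $\Gamma$ is the group of lifts of $G$. The second ingredient is the proof that $\Gamma$ is cocompact on pairs of points of $\hat Z$. For this we magnify the smallest cell that a given pair cannot avoid. The last step is modelled on Bowditch's use of nested annuli [Bo]. Theorems of Gerasimov [Ge] and Yaman [Y] then give relative hyperbolicity.

## 1. Trees of manifolds and their universal covers.

Throughout, $n\ge3$, and $\mathcal M$ is a finite family of closed connected topological $n$-manifolds, not all simply connected. Orientation conventions are those of [Sw1].

**Definition 1.1.** A *pinch sequence* for $\mathcal M$ consists of closed connected $n$-manifolds $N_k$, maps $p_k:N_{k+1}\to N_k$, and finite sets $S_k\subset N_k$ whose points are labelled by members of $\mathcal M$, such that:

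1. $N_1$ is a connected sum of members of $\mathcal M$;
2. $p_k$ is a homeomorphism over $N_k\setminus S_k$;
3. for every sufficiently small collared disc about a point of $S_k$ with label $M$, the preimage of this disc is $M$ minus the interior of a collared disc;
4. for all $k$ and $M$, the points with label $M$ in the sets $S_m$, $m\ge k$, have dense image in $N_k$.

Such sequences are obtained by repeatedly adding a connected summand and pinching it to a point. Their limit is $\mathcal X(\mathcal M)$, by Theorem 1.3 and Section 3 of [Sw1], which rest on [Sw2].

Fix a pinch sequence, with limit $Z$ and projections $q_k:Z\to N_k$. The fibres of $q_k$ are connected, and their diameters tend to 0 as $k\to\infty$. Let $\Lambda_k\subset N_k$ be the countable union of the images of the sets $S_m$, $m\ge k$. Since $q_k$ is a homeomorphism over $N_k^\circ=N_k\setminus\Lambda_k$, we regard $N_k^\circ$ as a subspace of $Z$.

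Put $F_k=\pi_1N_k$, with base point in $N_1^\circ$. As $n\ge3$, the inclusion $N_k\setminus S_k\subset N_{k+1}$ makes $F_k$ a free factor of $F_{k+1}$, and $p_k$ induces the retraction onto it. Put
$$K=\bigcup F_k\ \subset\ \hat F=\varprojlim F_k .$$
Then $K$ is the free product named in Theorem 1(1). After dropping initial terms, we assume that $F_1$ has infinitely many ends and trivial centralizer in $K$.

Let $\bar N_k=\tilde N_k\cup E_k$ be the end compactification of the universal cover of $N_k$. Thus $E_k$ is also the space of ends of $F_k$. The complement in $\tilde N_k$ of the lifts of $S_k$ embeds $F_k$-equivariantly in $\tilde N_{k+1}$. We call its image the *preferred copy*. Each small sphere about a lift of a point of $S_k$ separates $\tilde N_{k+1}$. Send everything lying beyond all these spheres to their centre. This defines a continuous $F_k$-equivariant surjection $\bar N_{k+1}\to\bar N_k$, which is injective except over the lifts of $S_k$. It is not a lift of $p_k$.

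**Definition 1.2.** Put $\hat Z=\varprojlim\bar N_k$, with projections $\rho_k$, and fix a metric $d$ on it.

The space $\hat Z$ is a continuum on which $K$ acts. Since $\rho_k$ is injective over $E_k$, we have compact subsets $E_1\subset E_2\subset\dots\subset\hat Z$. Their points will be called *tame*.

A *cell of level $k$* is a set $U=q_k^{-1}(D)$, where $D\subset N_k$ is a collared disc with $\partial D\cap\Lambda_k=\emptyset$. Since $\Lambda_k$ is countable, each point of $N_k$ has arbitrarily small such discs about it. The *sides* of the cell are $U$ and $U^*=q_k^{-1}(N_k\setminus\operatorname{int}D)$. For a side $X$, put $X^\circ=X\setminus\partial D$.

For $m\ge k$ the lifts of $\partial D$, called *walls*, cut $\tilde N_m$ into closed *chambers*. The dual graphs are trees, nested by means of the preferred copies. Their union $T_U$ is the Bass–Serre tree of a splitting of $K$ as a free product of two infinite groups. Its vertices are *$U$-vertices* or *$U^*$-vertices*, according to the side over which the chamber lies. We write $v_0$ for the $U^*$-vertex fixed by $F_k$.

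Each wall divides $\hat Z$ into two closed half-spaces, and no wall contains a tame point. The half-spaces that are bounded by a wall adjacent to a vertex $v$, and face away from $v$, are the *branches at $v$*. A tame point *lies at $v$* if it is in no branch at $v$. Equivalently, for some $m$ it is a limit of elements of $F_m\cap\operatorname{Stab}(v)$. In particular $E_k$ lies at $v_0$.

We need one more tree. For $m<m'$, choose small disjoint cells of level $m$ about the finitely many points over which $N_{m'}\to N_m$ is not injective. Let $T(m,m')$ be the tree dual to all their walls in $\tilde N_{m'}$. A vertex is *central* if its piece lies outside all these cells. The central vertices form one $F_{m'}$-orbit, and the one given by the preferred copy has stabilizer $F_m$.

**Lemma 1.3.**

1. *Every nonempty open subset of $\hat Z$ contains a $K$-translate of $E_1$.*
2. *Given $\eta>0$, for all large $k$ there is a finite family of cells of level $k$ whose interiors cover $Z$, and whose branches at $v_0$ all have diameter less than $\eta$.*
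3. *Each $\kappa\in K\setminus F_m$ maps the complement of one fibre of $\rho_m$ into one fibre of $\rho_m$. Both fibres are disjoint from $E_m$.*

**Proof:** (1) The open set contains a branch $\rho_k^{-1}(\tilde D)$ at $v_0$, where $\tilde D$ is a lift of a small disc. This branch contains a translate of $v_0$, hence one of $E_k$.

(2) If a wall adjacent to $v_0$ is in the preferred copy of $\tilde N_k$, its branch has the form $\rho_k^{-1}(\tilde D)$. Otherwise its branch is contained in a fibre of $\rho_k$. Take $k$ so large that these fibres have diameter less than $\eta$. The lifts of any disc form a null family in $\bar N_k$, so all lifts of sufficiently small discs are uniformly small. The claim follows.

(3) Let $\kappa\in F_{m'}$. It moves the preferred central vertex $c$ of $T(m,m')$. So it maps the complement of the branch at $c$ containing $\kappa^{-1}c$ into the branch containing $\kappa c$. Now let the cells shrink. ∎

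## 2. Lifts of homeomorphisms and Main Theorem.

Let $Z_m\to Z$ be the pullback of $\tilde N_m\to N_m$. The map $Z_m\to\tilde N_m$ is proper with connected fibres, so preimages of connected sets are connected. The group $\hat F$ acts on $Z_\infty=\varprojlim Z_m$. The preferred copies embed the preimage $\tilde N_k^\circ\subset\tilde N_k$ of $N_k^\circ$ in $Z_\infty$, equivariantly. We will use the fact that a connected open subset of $\tilde N_k$ meets $\tilde N_k^\circ$ in a connected set, since only countably many points are removed.

Let $h:Z\to Z'$ be a homeomorphism onto the limit of another pinch sequence, whose data carry primes. Each map $q'_mh$ factors up to homotopy through some $q_l$, so $h$ is covered by a map $Z_l\to Z'_m$. Once base points are chosen these maps are unique, and hence compatible. They give a homeomorphism $\tilde h:Z_\infty\to Z'_\infty$, equivariant with respect to an isomorphism of topological groups $\theta:\hat F\to\hat F'$. Changing the base points composes $\theta$ with an arbitrary inner automorphism of $\hat F'$.

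**Proposition 2.1.** *One can choose $\theta$ so that $\theta(K)=K'$. The isomorphism $\alpha=\theta|_K$ is then unique up to inner automorphisms of $K'$. For each $j$, the group $\alpha(F_j)$ is conjugate in $K'$ into $F'_m$, where $m$ depends only on $j$ and the modulus of continuity of $h^{-1}$.*

**Proof:** Fix $j$. Choose $m$ so that $h^{-1}$ maps each fibre of $q'_m$ into the interior of a cell of level $j$. Let $m'>m$ be so large that the image $H$ of $\theta(F_j)$ in $F'_{m'}$ is nontrivial. Choose the cells $U'_i$ defining $T'(m,m')$ so small that $h^{-1}(U'_i)\subset U_i$ for some cells $U_i$ of level $j$.

The part of $\tilde N_j^\circ$ lying over $Z\setminus U_i$ is connected and $F_j$-invariant. Its image in $\tilde N'_{m'}$ is connected and $H$-invariant, and it lies over the complement of $U'_i$. So $H$ fixes a $(U'_i)^*$-vertex of $T_{U'_i}$, for every $i$. An element that is hyperbolic on $T'(m,m')$ is hyperbolic on one of these trees. Hence the finitely generated group $H$ fixes a vertex of $T'(m,m')$. Edge stabilizers are trivial, so all these fixed vertices are unique, and the last one is therefore central.

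Thus $H\subset cF'_mc^{-1}$ for a unique $c$ in the kernel of $F'_{m'}\to F'_m$. By uniqueness, these elements are compatible as $m'$ grows. They define $c_j\in\hat F'$ with $\theta(F_j)\subset c_jF'_mc_j^{-1}$.

Free factors are malnormal. Applying this in each $F'_{m'}$ gives:

$(*)$ if $c\in\hat F'$ and $F'_m\cap cF'_mc^{-1}\ne1$, then $c\in F'_m$.

Normalize $\theta$ so that $c_1=1$. Then $(*)$, applied to the subgroup $\theta(F_1)$, gives $c_j\in K'$ for all $j$. So $\theta(K)\subset K'$. Likewise $\theta^{-1}(K')\subset cKc^{-1}$ for some $c\in\hat F$. Then $K\subset cKc^{-1}$, so $c\in K$ by $(*)$, and $\theta(K)=K'$. Uniqueness also follows from $(*)$. ∎

We call such an $\alpha$ a *lift* of $h$. Compositions and inverses of lifts are lifts. A monomorphism of finitely generated groups extends continuously to their end compactifications. So $\alpha$ induces an equivariant bijection between the sets of tame points, which maps each $E_m$ continuously into some $E'_{m'}$. We denote it by $\alpha$ too.

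**Lemma 2.2.** *Let $X\subset Z$ and $Y\subset Z'$ be sides with $Y\subset h(X^\circ)$, and let $\alpha$ be a lift of $h$. For each $Y$-vertex $w$ there is an $X$-vertex $v$ such that:*

1. *$\alpha^{-1}$ maps $\operatorname{Stab}(w)$ into $\operatorname{Stab}(v)$, and hence maps tame points lying at $w$ to points lying at $v$;*
2. *$\alpha$ maps all tame points of any one branch at $v$ into a single branch at $w$.*

**Proof:** Let $H$ be a nontrivial finitely generated subgroup of $\operatorname{Stab}(w)$. Take $m$ large, with $\alpha^{-1}(H)\subset F_m$. Then take $m'$ so large that $\alpha(F_m)\subset F'_{m'}$, that $w$ has a chamber in $\tilde N'_{m'}$, and that $\tilde h^{-1}$ induces a map $\psi:Z'_{m'}\to Z_m$.

Let $\Delta\subset Z'_{m'}$ be the preimage of the chamber of $w$. The set $\psi(\Delta)$ is connected and $\alpha^{-1}(H)$-invariant, and it lies over $X^\circ$. So it lies over a single chamber, whose vertex $v$ is fixed by $\alpha^{-1}(H)$. A nontrivial subgroup fixes at most one vertex, so $v$ does not depend on $H$, $m$ or $m'$. This proves (1).

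Let $B$ be the part of $\tilde N_m^\circ$ in the interior of a given branch at $v$. It is a connected subset of $Z_\infty$. Its image in $Z'_{m'}$ misses $\Delta$, because $\psi$ maps this image back to $B$. So the image of $B$ in $\tilde N'_{m'}$ lies in one branch at $w$.

Now let $x\in E_m$ be in the given branch, and write $x=\lim f_i$ with $f_i\in F_m$. For a fixed $z\in\tilde N_m^\circ$ we have $f_iz\in B$ for large $i$. The images of these points converge to $\alpha(x)$. As $m$ is arbitrarily large, (2) follows. ∎

**Proposition 2.3.** *Every lift $\alpha$ extends to a homeomorphism $\hat Z\to\hat Z'$.*

**Proof:** Tame points are dense, and the situation is symmetric. So it suffices to show that $\alpha(x_i)$ is a Cauchy sequence whenever tame points $x_i$ converge to some $z\in\hat Z$.

Fix $\eta>0$, and take a family of cells in $Z'$ as in Lemma 1.3(2). For large $m$ we have $\alpha^{-1}(F'_1)\subset F_m$, and $Z$ is covered by the interiors of finitely many cells $U_j=q_m^{-1}(D_j)$, each mapped by $h$ into the interior of a member $U'$ of the family. Apply Lemma 2.2 with $X=U_j^*$, $Y=(U')^*$ and $w=v_0$. The vertex $v$ is fixed by $\alpha^{-1}(F'_1)$, so $v=v_0$. Hence, for every lift $\tilde D_j$ of $D_j$, the tame points of $\rho_m^{-1}(\tilde D_j)$ have image of diameter less than $\eta$. If $z\notin E_m$, it follows that the points $\alpha(x_i)$ are eventually within $\eta$ of each other.

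Let $z\in E_m$. For the terms with $x_i\in E_m$ we have $\alpha(x_i)\to\alpha(z)$. For the other terms, fix one lift $\tilde D_j$ of each $D_j$, and a tame point $y_j$ over it. Then $x_i$ lies over $f_i\tilde D_j$ for some $j=j(i)$ and some $f_i\in F_m$ with $f_i\to z$. So $\alpha(x_i)$ is within $\eta$ of $\alpha(f_i)\alpha(y_j)$.

Each $F'_{m'}$ acts on $E'_{m'}$ as a convergence group. The sequence $\alpha(f_i)$ has attracting point $\alpha(z)$. Its repelling points lie in $\alpha(E_m)$, which contains no $\alpha(y_j)$. Thus $\alpha(f_i)\alpha(y_j)\to\alpha(z)$, and $\limsup d(\alpha(x_i),\alpha(z))\le\eta$. ∎

From now on, $G$ is a torsion-free hyperbolic group with $\partial G=Z$. Let $\Gamma$ be the group of pairs $(g,\alpha)$, where $g\in G$ and $\alpha$ is a lift of $g$. We say that $(g,\alpha)$ *lies over* $g$. By Proposition 2.1, $\Gamma$ is an extension of $G$ by $K$, and it does not depend on how $\partial G$ is presented by a pinch sequence. By Proposition 2.3, it acts on $\hat Z$, extending the action of $K$.

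**Main Theorem.** *$\Gamma$ acts on $\hat Z$ as a geometrically finite convergence group. Its maximal parabolic subgroups are the maximal one-ended finitely generated subgroups of $K$. The group $\Gamma$ is finitely generated and hyperbolic relative to these subgroups, with Bowditch boundary $\hat Z$.*

## 3. Proof of Main Theorem.

Fix a word metric on $G$, and write $|g|$ for the word length.

**Lemma 3.1.** *For all $\eta>0$ and $m$ there is $L$ with the following property. If $\gamma\in\Gamma$ lies over $g$ and $|g|>L$, then there are sets $A,B\subset\hat Z$ of diameter less than $\eta$ with $\gamma(\hat Z\setminus A)\subset B$ and $\gamma E_m\subset B$.*

**Proof:** Take a family of cells of level at least $m$ as in Lemma 1.3(2). The group $G$ is a convergence group on $Z$. So for all but finitely many $g$, the family has members $U,V$ with $gU^*\subset V^\circ$, that is, $V^*\subset gU^\circ$.

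Apply Lemma 2.2 with $X=U$, $Y=V^*$ and $w=v_0$. We get a $U$-vertex $v$. Let $A$ be the branch at $v_0\in T_U$ that contains $v$. The open set $\hat Z\setminus A$ contains $E_m$ and lies in one branch at $v$. Its tame points, and hence all its points, are mapped into one branch $B$ at $v_0\in T_V$. ∎

**Lemma 3.2.** *$\Gamma$ acts on $\hat Z$ as a convergence group.*

**Proof:** We must show that for each $\eta$, all but finitely many elements map the complement of a set of diameter less than $\eta$ into another such set. By Lemma 3.1 only finitely many cosets of $K$ matter, so it suffices to treat $K$. Choose $m$ so that the fibres of $\rho_m$ have diameter less than $\eta$. Lemma 1.3(3) deals with the elements outside $F_m$. For the elements of $F_m$, use the classical fact that $F_m$ is a convergence group on $\bar N_m$. ∎

**Lemma 3.3.** *Every $\gamma\in\Gamma\setminus K$ is loxodromic.*

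**Proof:** Let $\gamma$ lie over $g$. Then $g$ is loxodromic on $Z$, and $\gamma$ has infinite order. Fix $o\in E_1$. For large $m$ we have $\gamma o\in E_m$, and there are disjoint cells $U,V$ of level $m$ about the repelling and the attracting point of $g$. For large $j$ we have $g^jU^*\subset V^\circ$.

The points $o$ and $\gamma o$ lie at $v_0\in T_U$. By Lemma 2.2(1), applied to $h=g^{-j}$, the points $\gamma^jo$ and $\gamma^{j+1}o$ lie at one $V$-vertex. So all $\gamma^jo$ with $j$ large lie at one $V$-vertex. Likewise all $\gamma^{-j}o$ with $j$ large lie at one $U$-vertex.

These two sets are separated by a wall of $U$ and by a disjoint wall of $V$, so their closures are disjoint. If $\gamma$ were parabolic, both sequences would converge to its fixed point. ∎

**Proposition 3.4.** *$\Gamma$ acts cocompactly on the space of pairs of distinct points of $\hat Z$.*

The proof of this proposition occupies Section 4. Here we deduce Main Theorem from it.

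By Gerasimov's theorem [Ge], a convergence action that is cocompact on pairs is geometrically finite. By Tukia [T], it then has finitely many orbits of parabolic points. By Yaman [Y], if a group acts geometrically finitely on a perfect metrizable compactum, with finitely generated maximal parabolic subgroups, then it is finitely generated and hyperbolic relative to them, and the compactum is its Bowditch boundary. So it remains to identify the maximal parabolic subgroups.

Let $P$ be a parabolic subgroup. It is infinite and has no loxodromic elements, so $P\subset K$ by Lemma 3.3. An element that is hyperbolic on the Bass–Serre tree of the free product $K$ has infinite order and fixes two tame points, so it is loxodromic. Thus $P$ consists of elliptic elements. Edge groups are trivial, so $P$ lies in a conjugate of a factor, and hence in some $F_m$.

By Dunwoody [Du], $F_m$ acts cocompactly on a tree with finite edge groups, whose vertex groups are finitely generated and finite or one-ended. As before, the elements of $P$ are elliptic. Since $P$ is infinite and the edge groups have bounded order, $P$ lies in a one-ended vertex group.

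Conversely, a one-ended finitely generated subgroup of $K$ has a single limit point in $\hat Z$, so it is parabolic. This proves Main Theorem. ∎

## 4. Proof of Proposition 3.4.

For $\beta\in\Gamma$ put $d_\beta(x,y)=d(\beta^{-1}x,\beta^{-1}y)$. We need a positive lower bound for $\sup_\beta d_\beta(x,y)$, uniform over all $x\ne y$. We obtain it first for tame points.

Let $X$ be a side, let $g\in G$, and let $\gamma$ lie over $g$. A set of tame points *stays in $gX$* if its image under $\gamma^{-1}$ lies at a single $X$-vertex. This depends on $g$ and $X$, but not on $\gamma$. The set *avoids* the translated cell $gU$ if it stays in $gU^*$.

**Claim 4.1.** *If a set of tame points stays in $gY$, and $gY\subset g'X^\circ$, then it stays in $g'X$. Consequently:*

1. *a set that stays in a cell avoids all translated cells disjoint from that cell;*
2. *a finite set of tame points avoids all translated cells of sufficiently small diameter.*

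**Proof:** The first assertion is Lemma 2.2(1) for $h=g^{-1}g'$, and (1) is a special case. For (2), let the set be contained in $E_m$. It then stays in $U^*$ for every cell $U$ of level $m$. Every sufficiently small subset of $Z$ lies in the interior of such a cell. ∎

We write $(\xi|\zeta)_u$ for Gromov products on $G\cup Z$, and omit $u$ when $u=1$. The symbol $O(1)$ stands for quantities bounded in terms of the Cayley graph of $G$ alone. For $V\subset Z$ and a finite set $Q\subset G$ put
$$\operatorname{depth}_uV=\inf_{\xi,\zeta\in V}(\xi|\zeta)_u,\qquad \operatorname{depth}_QV=\min_{u\in Q}\operatorname{depth}_uV .$$
Large depth means small diameter. We will use the standard identity
$$(\xi|\zeta)_u=(\xi|\zeta)+|u|-(\xi|u)-(\zeta|u)+O(1).\tag{D}$$

Fix a constant $c_1$ that is large compared with the $O(1)$ terms below. Choose a finite family $\mathcal C$ of cells of one level, of depth much greater than $c_1$, whose interiors cover $Z$. For large $c_2$, each shadow $\{\xi:(\xi|u)\ge c_2\}$ is smaller than a Lebesgue number of this cover. It is nonempty when $|u|$ is large. So for all $u$ of sufficiently large length we can choose $C(u)\in\mathcal C$ with
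$$(\xi|u)\ge c_1\ \text{ for }\xi\in C(u),\qquad(\xi|u)\le c_2\ \text{ for }\xi\in C(u)^*.$$

**Lemma 4.2.** *For every $c$ there are $l$ and $\varepsilon>0$ with the following property. Let $x\ne y$ be tame, and let $C_1,\dots,C_r$, $0\le r\le2$, be disjoint members of $\mathcal C$. Suppose that $\{x,y\}$ stays in none of the $C_i$, and avoids every cell of depth greater than $c$ that is disjoint from all the $C_i$. Then $d_\kappa(x,y)\ge\varepsilon$ for some $\kappa\in K$. If $r=0$, then $x$ and $y$ lie in one $K$-translate of $E_l$.*

**Proof:** Take $l$ at least the level of $\mathcal C$, and so large that small discs in $N_l$ define cells of depth greater than $c$. Let $x,y\in E_m$ with $m>l$. Consider the points of $N_l$ outside the sets $q_l(C_i)$ over which $N_m\to N_l$ is not injective. Choose small disjoint cells $U_j$ of level $l$ about them.

Cut $\tilde N_m$ along the walls of all the $C_i$ and $U_j$, and let $T$ be the dual tree. Call a vertex central if its piece lies outside all these cells. Each of $x,y$ determines a vertex or an end of $T$, and they do not determine the same end.

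The geodesic in $T$ between them contains no $U_j$-vertex, since $U_j$ is avoided. It is not a single $C_i$-vertex, by assumption. So it contains a central vertex. After translating by $F_m$, we may assume that the corresponding piece $\Delta$ is in the preferred copy of $\tilde N_l$. Each of $x,y$ is now either a point of $E_l$, or lies behind a $C_i$-wall of $\Delta$. They do not lie behind the same wall. This proves the last assertion.

Suppose that one of them, say $x$, lies behind a wall. Translate by $F_l$ so that this is a fixed wall of $C_i$. Then $\rho_l(x)$ is in a fixed closed half-space of $\bar N_l$. The point $\rho_l(y)$ is outside this half-space and outside a fixed collar of it. This bounds $d(x,y)$ from below.

Suppose finally that $x,y\in E_l$. Distinct ends of $F_l$ are separated by an edge of its Dunwoody tree. There are finitely many orbits of edges, and each edge splits $E_l$ into two disjoint compact sets. So again a translate of the pair is a definite distance apart. ∎

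A *dumbbell* is the union of a geodesic segment in $G$ with two balls about its endpoints. A single point is allowed. Dumbbells are $O(1)$-quasiconvex.

**Lemma 4.3.** *There are $R_0$ and $\varepsilon>0$ such that, for all tame $x\ne y$ and every dumbbell $Q$, one of the following holds:*

1. *$d_\beta(x,y)\ge\varepsilon$ for some $\beta$ lying over a point outside $Q$;*
2. *$\{x,y\}$ avoids every translated cell $V$ with $\operatorname{depth}_QV>R_0$.*

**Proof:** Take $R_0$ large compared with $c_2$, and assume that (2) fails. Let $R$ be the supremum of $\operatorname{depth}_QV$ over the translated cells $V$ that are not avoided. Then $R>R_0$, and $R$ is finite by Claim 4.1(2). Choose such a $V$, and $u_0\in Q$, with $\operatorname{depth}_{u_0}V=\operatorname{depth}_QV>R-1$.

Consider a vertex at distance $R+O(1)$ from $u_0$ on a ray from $u_0$ to a point of $V$. The statement is $\Gamma$-invariant, so we may assume that this vertex is 1. Then $(\xi|u_0)=O(1)$ for all $\xi\in V$, and $\operatorname{depth}V=O(1)$ by (D). For $u\in Q$ we get
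$$|u|\ge\operatorname{depth}_uV-\operatorname{depth}V-O(1)\ge R-O(1).$$
So $1\notin Q$. By quasiconvexity, $(u|u_0)\ge R-O(1)$ for all $u\in Q$.

The cell $C=C(u_0)$ is disjoint from $V$, by the choice of $c_1$. So $\{x,y\}$ does not stay in $C$, by Claim 4.1(1).

For $\xi\notin C$ and $u\in Q$, hyperbolicity gives $(\xi|u)\le c_2+O(1)$. By (D), every cell $V'$ disjoint from $C$ satisfies
$$\operatorname{depth}_QV'\ge\operatorname{depth}V'+R-2c_2-O(1).$$
By the definition of $R$, such a cell is avoided once its depth exceeds $2c_2+O(1)$. Lemma 4.2 now gives (1), with $\beta$ lying over 1. ∎

**Lemma 4.4.** *There is $\varepsilon>0$ with the following properties.*

1. *For all tame $x\ne y$ there is $\beta\in\Gamma$ with $d_\beta(x,y)\ge\varepsilon$.*
2. *For every $L$ there is $m$ such that the following holds. Let $\sigma,\tau\in\Gamma$ lie over $u,u'$, and let $x\in\sigma E_1$ and $y\in\tau E_1$ be distinct. Then either $y\in\sigma E_m$, or $d_\beta(x,y)\ge\varepsilon$ for some $\beta$ lying over a point at distance greater than $L$ from both $u$ and $u'$.*

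**Proof:** For (1), apply Lemma 4.3 with $Q=\{1\}$. In its second case, apply Lemma 4.2 with $r=0$.

For (2), let $Q$ be the union of a geodesic $[u,u']$ with the $L$-balls about its ends. We may assume that the second case of Lemma 4.3 holds.

Suppose first that the distance from $u$ to $u'$ exceeds $2L$ by a sufficiently large constant. Translate so that 1 is a middle vertex of $[u,u']$. Since $(u|u')=0$, the cells $C(u)$ and $C(u')$ are disjoint.

By (D), the set $u^{-1}C(u)^*$ has depth at least $|u|-2c_2-O(1)$. So it lies in the interior of some $U\in\mathcal C$, that is, $uU^*\subset C(u)^\circ$. The point $x$ stays in $uU^*$. By Claim 4.1 it stays in $C(u)$ and avoids $C(u')$. Likewise $y$ avoids $C(u)$. So the pair stays in neither cell.

For $\xi\notin C(u)\cup C(u')$ we have $(\xi|t)\le c_2+O(1)$ for all $t\in Q$. For $t\in[u,u']$ this is clear. For $t$ in the ball about $u$ it holds because $(t|u)\ge|u|-L$ is large, and similarly for $u'$. By (D), every cell disjoint from $C(u)\cup C(u')$ of depth greater than $R_0+2c_2+O(1)$ is avoided. Lemma 4.2 gives the required $\beta$, lying over 1, with $\varepsilon$ independent of $L$.

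In the remaining case, the diameter of $Q$ is bounded in terms of $L$. Translate so that $\sigma=1$. Then all cells of depth greater than some $c=c(L)$ are avoided. By Lemma 4.2 with $r=0$, we have $x,y\in\kappa E_m$, where $\kappa\in K$ and $m$ depends only on $L$. As $x\in E_1$, Lemma 1.3(3) gives $\kappa\in F_m$. So $y\in E_m$. ∎

We now treat arbitrary pairs. Let $o,o'\in E_1$ be the attracting and repelling points of a loxodromic element $f\in F_1$. Decrease the constant $\varepsilon$ of Lemma 4.4 so that $d(o,o')\ge\varepsilon$, and put $\eta=\varepsilon/100$. Suppose, for a contradiction, that $x\ne y$ satisfy $d_\beta(x,y)<\varepsilon/4$ for all $\beta\in\Gamma$.

By Lemma 1.3(1) there are points $x_i\to x$ and $y_i\to y$ in the orbit $Ko$. Put
$$\mathcal B_i=\{\beta\in\Gamma:\ d_\beta(x_i,y_i)\ge\varepsilon/2\}.$$
Each $\beta$ belongs to only finitely many $\mathcal B_i$. So by Lemma 3.2 there are numbers $r_i\to0$ such that each $\beta\in\mathcal B_i$ has an *exceptional set*. By this we mean a set of $d$-diameter less than $r_i$ whose complement has $d_\beta$-diameter less than $r_i$.

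Fix a large $i$. An exceptional set of $\beta$ contains exactly one of $x_i,y_i$, and we say accordingly that $\beta$ has *type $x$* or *type $y$*. It cannot have both types, since then $\hat Z$ would have diameter less than $2r_i$. The exceptional set also contains $\beta o$ or $\beta o'$.

Both types occur. Indeed, if $x_i=\kappa o$, then $\kappa f^j$ belongs to $\mathcal B_i$ and has type $x$ for large $j$.

For $\beta\in\mathcal B_i$ put
$$D_\beta=\{z:d_\beta(z,x_i)>\varepsilon/4\},\qquad D'_\beta=\{z:d_\beta(z,y_i)>\varepsilon/4\}.$$
Any infinite sequence of distinct elements of type $x$ has a subsequence along which $d_\beta$ collapses the compact subsets of the complement of one point. This point must be $x_i$. Along the subsequence, every $z\ne x_i$ eventually lies in $D_\beta$. So the sets $D_\beta$ of type $x$ admit no infinite strictly descending chain.

Choose $\sigma$ of type $x$ with $D_\sigma$ minimal among the elements of this type. Choose likewise $\tau$ of type $y$ with $D'_\tau$ minimal. Take points $p\in\sigma E_1$ and $p'\in\tau E_1$ in their exceptional sets. Then $d(p,x_i)$, $d(p',y_i)$, $d_\sigma(p',y_i)$ and $d_\tau(p,x_i)$ are all less than $r_i<\eta$.

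Let $L$ be given by Lemma 3.1 for $\eta$ and $E_1$. Let $m$ be given by Lemma 4.4(2) for this $L$. Neither depends on $i$.

**Claim 4.5.** *We have $p'\in\sigma E_m$.*

**Proof:** Otherwise there is $\beta$ with $d_\beta(p,p')\ge\varepsilon$ such that Lemma 3.1 applies to both $\beta^{-1}\sigma$ and $\beta^{-1}\tau$. Applying it to $\beta^{-1}\sigma$, we write $\hat Z=A\cup B$, where $A$ has $d_\sigma$-diameter less than $\eta$, $B$ has $d_\beta$-diameter less than $\eta$, and $p\in B$.

Since $p'\notin B$, we have $p'\in A$. So all points of $A$ are at $d_\sigma$-distance at least $\varepsilon/2-2\eta$ from $x_i$. Hence $x_i\in B$, which gives $d_\beta(x_i,p)<\eta$ and
$$D_\beta\subset A\subset\{z:d_\sigma(z,x_i)>\varepsilon/3\}\subsetneq D_\sigma .$$
The last inclusion is strict because $\hat Z$ is connected.

By symmetry, $d_\beta(y_i,p')<\eta$ and $D'_\beta\subsetneq D'_\tau$. Thus $\beta\in\mathcal B_i$, and whichever type it has, minimality is contradicted. ∎

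Now let $i$ vary. The sets $\sigma_iE_m$ contain points tending to $x$ and points tending to $y$. By Lemma 3.1, the images of the $\sigma_i$ in $G$ are bounded. So along a subsequence $\sigma_i=\kappa_i\gamma$, with $\gamma$ fixed and $\kappa_i\in K$.

Choose $m'$ with $\gamma E_m\subset E_{m'}$ and $\rho_{m'}(x)\ne\rho_{m'}(y)$. For large $i$, the set $\kappa_iE_{m'}$ is not contained in one fibre of $\rho_{m'}$. So $\kappa_i\in F_{m'}$, by Lemma 1.3(3). Hence $x,y\in E_{m'}$. This contradicts Lemma 4.4(1), and Proposition 3.4 follows. ∎

## 5. Applications of Main Theorem.

*Spherical boundaries and the proof of Theorem 1.*

Parts (1) and (2) follow from the construction and Main Theorem. For (3) we must show that $\hat Z\cong S^n$. We use two standard facts. A cell-like map between closed manifolds of the same dimension is a near-homeomorphism (see the appendix of [Sw1] for references). The limit of an inverse sequence of compacta and near-homeomorphisms is homeomorphic to its terms [Br].

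Under either hypothesis, $\tilde N_k$ is the universal cover of a connected sum of manifolds covered by $\mathbb R^n$, $S^n$ or $S^{n-1}\times\mathbb R$. For $n=3$ this is the geometrization theorem, applied to the orientation cover of $N_k$. Each of the three model spaces has end compactification $S^n$.

The lifts of the summing spheres cut $\tilde N_k$ into a tree of pieces. For a finite subtree, collapse each complementary half-space of $\bar N_k$ to a point. The result is a finite connected sum of spheres, so it is a sphere. The space $\bar N_k$ is the limit of these quotients. By the generalized Schoenflies theorem, the bonding maps collapse discs. Hence $\bar N_k\cong S^n$.

By the same theorem, the fibres of $\bar N_{k+1}\to\bar N_k$ are nested intersections of discs. So these maps are cell-like, and $\hat Z\cong S^n$. ∎

**Remark 5.1.** If all the groups $\pi_1M$ are virtually free, then $\Gamma$ is hyperbolic. For instance, let $\partial G\cong\mathcal X(S^1\times S^{n-1})$ with $n\ge5$. Then $\Gamma$ is torsion-free with boundary $S^n$. By [BLW], $G$ is the quotient of the fundamental group of a closed aspherical $(n+1)$-manifold by a free normal subgroup.

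*Aspherical manifolds and the proof of Theorem 2.*

Now $\Gamma$ is torsion-free. Its maximal parabolic subgroups are the conjugates of the free factors $\pi_1M$ of $K$, and they generate $K$. Let $\mathcal P=\{\pi_1M_1,\dots,\pi_1M_s\}$ represent their conjugacy classes in $\Gamma$. By [Da], $\Gamma$ has a finite classifying space.

We compute the Čech cohomology of $\hat Z$. The manifold $\tilde N_k$ is a tree-like connected sum of contractible manifolds, so $H_j(\tilde N_k)=0$ for $0<j<n-1$. By duality, $H^j_c(\tilde N_k)=0$ for $1<j<n$, and $H^n_c(\tilde N_k)=\mathbb Z$. As $E_k$ is 0-dimensional, $\check H^j(\bar N_k)=H^j_c(\tilde N_k)$ for $j\ge2$. The map $\check H^0(E_k)\to H^1_c(\tilde N_k)$ is onto, because $H^1(\tilde N_k)=0$. So $\check H^1(\bar N_k)=0$. Each bonding map is a homeomorphism over some open ball, and so is an isomorphism on $\check H^n$. Thus $\hat Z$ has the Čech cohomology of $S^n$.

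For a relatively hyperbolic pair of type $F_\infty$, the group $H^j(\Gamma,\mathcal P;\mathbb Z\Gamma)$ is the reduced Čech cohomology of the Bowditch boundary in degree $j-1$ [MW, Theorem 1.1]. In our case it is $\mathbb Z$ for $j=n+1$, and zero otherwise. By [DH, Theorem C], this makes $(B\Gamma,\bigsqcup M_i)$ a Poincaré pair of dimension $n+1$. This proves (1).

Under the hypothesis of (2), $\Gamma$ satisfies the Farrell–Jones conjectures in $K$- and $L$-theory, because its peripheral subgroups do [Ba]. By [DH, Theorem D], an aspherical Poincaré pair of dimension at least 5 with such a fundamental group, whose boundary is a nonempty closed manifold, is realized by a compact manifold with that boundary. This gives $W$.

Let $W_K$ be the cover of $W$ corresponding to $K$. Its boundary components map homeomorphically to those of $W$. They correspond bijectively to the $K$-conjugacy classes of maximal parabolic subgroups, that is, to the free factors of $K$. Join them by suitable arcs to a base point. The resulting aspherical space maps to $W_K$ by a $\pi_1$-isomorphism, hence by a homotopy equivalence. So coning off the boundary components of $W_K$ gives a contractible space. The group $G$ acts on it as a group of covering transformations, and the quotient is $W$ with its boundary components coned off. ∎

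**Question 5.2.** Our method gives nothing for simply connected manifolds, where $K$ is trivial. It also fails for $n=2$, where $F_{k+1}\to F_k$ has no section. *Is every torsion-free hyperbolic group with Pontryagin sphere boundary the fundamental group of an aspherical 3-pseudomanifold?* Such groups need not be cubulable [MR].

## 6. Quasi-isometries and the groups of Mosher and Sageev.

**Theorem 6.1.** *Let $G,G'$ be as in Theorem 1, with extensions $\Gamma,\Gamma'$. Let $\varphi:G\to G'$ be a quasi-isometry, and let $\alpha:K\to K'$ be a lift of $\partial\varphi$. Then $\varphi$ is covered by a quasi-isometry $\Phi:\Gamma\to\Gamma'$ with $\Phi(\kappa\gamma)=\alpha(\kappa)\Phi(\gamma)$ for all $\kappa\in K$ and $\gamma\in\Gamma$.*

**Proof:** The maps $h_g=\varphi(g)^{-1}\circ\partial\varphi\circ g$, $g\in G$, are boundary maps of uniform quasi-isometries taking 1 to 1. So they and their inverses are equicontinuous.

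Fix $j$. By Proposition 2.1 there is one $m$ such that every lift of every $h_g$ maps $F_j$ into a conjugate of $F'_m$. Up to conjugacy, this restriction is determined by the homotopy class of $q'_mh_g$. By equicontinuity, only finitely many such classes occur.

We can therefore choose lifts $\alpha_g$ of $h_g$ that have only finitely many restrictions to $F_1$. Since $F_1$ has trivial centralizer, they have only finitely many restrictions to each $F_j$. The inverses $\alpha_g^{-1}$ have finitely many restrictions to the finitely many groups $\alpha_g(F_1)$. By the same argument, they have finitely many restrictions to each $F'_j$.

For $\gamma$ lying over $g$, put $\Phi(\gamma)=\alpha\gamma\alpha_g^{-1}$. This is an element of $\Gamma'$ lying over $\varphi(g)$, and $\Phi$ is equivariant as stated. Let $a$ range over a finite generating set of $\Gamma$, and let $\bar a$ be its image in $G$. The elements
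$$\Phi(\gamma)^{-1}\Phi(\gamma a)=\alpha_g\,a\,\alpha_{g\bar a}^{-1}$$
have only finitely many restrictions to $F'_1$.

An element of $\Gamma'$ that restricts to the identity of $F'_1$ fixes the infinite set $E'_1$. So it lies in $K'$ by Lemma 3.3, and it is therefore trivial. Thus only finitely many elements occur above, and $\Phi$ is Lipschitz.

The same construction for a quasi-inverse of $\varphi$, with the lift $\alpha^{-1}$, gives a Lipschitz map $\Phi':\Gamma'\to\Gamma$. The elements $\Phi'(\Phi(\gamma))^{-1}\gamma=\alpha'_{\varphi(g)}\alpha_g$ have finitely many restrictions to $F_1$, so they are finite in number. The same holds for the other composition. Hence $\Phi$ is a quasi-isometry. ∎

**Lemma 6.2.** *For $G=G(M)$ as in Theorem 3, the extension $\Gamma\to G$ is isomorphic to $\pi_1M\to G(M)$.*

**Proof:** By [FM] and Section 6 of [Sw1], $G$ acts freely and cocompactly on a $CAT(-1)$ space $\mathbb X$, which is a Riemannian manifold outside a discrete set $\Sigma$. The quotient of $\mathbb X\setminus\Sigma$ is homeomorphic to $M$. Fix $x_0\in\Sigma$. It is shown there that the spheres $N_k$ about $x_0$ that meet $\Sigma$, together with the geodesic projections, form a pinch sequence with limit $\partial G$. Let $B_k$ be the ball bounded by $N_k$. Put $K_0=\pi_1(\mathbb X\setminus\Sigma)$, which is the kernel of $\pi_1M\to G$.

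Remove from $B_k\setminus\Sigma$ the finitely many segments $[x_0,p]$ with $p\in\Sigma\cap B_k$. They have codimension $n\ge3$, so the fundamental group does not change. Geodesics do not branch outside $\Sigma$, so what remains deformation retracts radially outwards onto $N_k\setminus\Sigma$. Thus $\pi_1(B_k\setminus\Sigma)=F_k$, compatibly with inclusions, and $K_0=K$. The same deformation shows that for loops in $\mathbb X\setminus\Sigma$ lying outside $B_m$, geodesic projection to $N_m$ induces the retraction $K\to F_m$.

Since $K$ has trivial centre, it remains to compare the two outer actions of $G$ on $K$. Fix $g\in G$ and $j$. Choose a map $\iota$ of a finite connected graph to $N_j^\circ\subset\partial G$ that carries all of $F_j$. Its points are rays from $x_0$ that miss $\Sigma$ from $N_j$ onwards. Let $\iota_t$ be the map given by their positions at a large time $t$.

Up to conjugacy, $g\iota_t$ represents the action of $g$ on $F_j$ that comes from $\pi_1M$. As $t\to\infty$, the projection of $g\iota_t$ to $N_m$ converges uniformly to $q_mg\iota$. The latter map represents the action of a lift of $g$, followed by the retraction to $F_m$. Taking $m$ large, we see that the two actions agree on $F_j$ up to conjugation. The conjugating element does not depend on $j$, because $F_1$ has trivial centralizer. ∎

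**Proof of Theorem 3:** By Lemma 6.2, the canonical extensions of $G=G(M)$ and $G'=G(M')$ are the lattices $\Gamma=\pi_1M$ and $\Gamma'=\pi_1M'$. An isomorphism $G\to G'$ thus induces an isomorphism $\Gamma\to\Gamma'$. Part (1) follows from Mostow–Prasad rigidity.

Let $\varphi:G\to G'$ be a quasi-isometry. The boundaries are then homeomorphic, so $M$ and $M'$ have the same dimension $n+1$. Lift $\varphi$ to $\Phi:\Gamma\to\Gamma'$ by Theorem 6.1. By Schwartz [Sc], every quasi-isometry between non-uniform lattices in $\operatorname{Isom}\mathbb H^{n+1}$, $n\ge2$, is at bounded distance from an isometry of $\mathbb H^{n+1}$. Let $s$ be this isometry for $\Phi$.

For $\kappa\in K$, the isometries $s\kappa$ and $\alpha(\kappa)s$ are at bounded distance on a $\Gamma$-orbit, so they are equal. Hence $sKs^{-1}=K'$.

The group $K'$ is discrete, and its limit set is the whole sphere. So its normalizer $\Pi$ in $\operatorname{Isom}\mathbb H^{n+1}$ is discrete. It contains the lattices $\Gamma'$ and $s\Gamma s^{-1}$, necessarily with finite index. So $G$ and $G'$ both embed with finite index in $\Pi/K'$, which proves (2).

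When $M=M'$, the argument shows that every quasi-isometry of $G$ is at bounded distance from one induced by an element of $\Pi/K$. This proves (3). ∎

## References

[Ba] A. Bartels, *Coarse flow spaces for relatively hyperbolic groups*, Compos. Math. 153 (2017), 745–779.

[BLW] A. Bartels, W. Lück, S. Weinberger, *On hyperbolic groups with spheres as boundary*, J. Differential Geom. 86 (2010), 1–16.

[Bo] B. Bowditch, *A topological characterisation of hyperbolic groups*, J. Amer. Math. Soc. 11 (1998), 643–667.

[Br] M. Brown, *Some applications of an approximation theorem for inverse limits*, Proc. Amer. Math. Soc. 11 (1960).

[Da] F. Dahmani, *Classifying spaces and boundaries for relatively hyperbolic groups*, Proc. London Math. Soc. 86 (2003), 666–684.

[DG] F. Dahmani, V. Guirardel, *Recognizing a relatively hyperbolic group by its Dehn fillings*, arXiv:1506.03233.

[DH] J. F. Davis, J. A. Hillman, *Aspherical manifolds with boundary*, arXiv:2501.12509.

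[Du] M. Dunwoody, *The accessibility of finitely presented groups*, Invent. Math. 81 (1985), 449–457.

[FG] H. Fischer, C. Guilbault, *On the fundamental groups of trees of manifolds*, Pacific J. Math. 221 (2005), 49–79.

[FM] K. Fujiwara, J. F. Manning, *CAT(0) and CAT(−1) fillings of hyperbolic manifolds*, J. Differential Geom. 85 (2010), 229–270.

[Ge] V. Gerasimov, *Expansive convergence groups are relatively hyperbolic*, Geom. Funct. Anal. 19 (2009), 137–169.

[GHM] D. Groves, P. Haïssinsky, J. F. Manning, D. Osajda, A. Sisto, G. Walsh, *Drilling hyperbolic groups*, arXiv:2406.14667.

[GMS] D. Groves, J. F. Manning, A. Sisto, *Boundaries of Dehn fillings*, arXiv:1612.03497.

[J] W. Jakobsche, *Homogeneous cohomology manifolds which are inverse limits*, Fund. Math. 137 (1991), 81–95.

[LT] J.-F. Lafont, B. Tshishiku, *Hyperbolic groups with boundary an n-dimensional Sierpinski space*, arXiv:1505.03817.

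[MR] J. F. Manning, L. Ruffoni, *Incubulable hyperbolic 3-pseudomanifold groups*, arXiv:2601.02655.

[MS] L. Mosher, M. Sageev, *Non-manifold hyperbolic groups of high cohomological dimension*, preprint, 1997.

[MW] J. F. Manning, O. Wang, *Cohomology and the Bowditch boundary*, arXiv:1806.07074.

[O] OpenAI, *A modulus proof of Cannon's conjecture*, preprint, 2026.

[Sc] R. Schwartz, *The quasi-isometry classification of rank one lattices*, Publ. Math. IHÉS 82 (1995), 133–168.

[Sw1] J. Świątkowski, *Trees of manifolds as boundaries of spaces and groups*, arXiv:1304.5067.

[Sw2] J. Świątkowski, *Trees of metric compacta and trees of manifolds*, arXiv:1304.5064.

[T] P. Tukia, *Conical limit points and uniform convergence groups*, J. Reine Angew. Math. 501 (1998), 71–98.

[Y] A. Yaman, *A topological characterisation of relatively hyperbolic groups*, J. Reine Angew. Math. 566 (2004), 41–89.
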